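# Irreducible mod $p$ representations without central character: $\mathrm{GL}_n(\mathbb Q_p)$ and all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a nonarchimedean local field of any residue characteristic $p$. We prove that $\mathrm{GL}_n(F)$ has an irreducible smooth $\overline{\mathbb F}_p$-representation without central character unless $n=1$ or $(n,F)=(2,\mathbb Q_p)$. In the same range we construct continuum many nonadmissible irreducible representations with scalar endomorphisms and a Hecke eigenvalue. We also treat most split reductive groups.

## 1. Introduction

Let $F$ have ring of integers $\mathcal O$, uniformizer $\varpi$, and residue field $k$ of characteristic $p$. All representations are smooth, over a field $E$ of characteristic $p$. A *weight* is an irreducible representation $\tau$ of $K=\mathrm{GL}_n(\mathcal O)$. An irreducible representation $\pi$ of $G=\mathrm{GL}_n(F)$ *has a Hecke eigenvalue* if, for some $\tau$, the algebra $\operatorname{End}_G(\operatorname{ind}_K^G\tau)$ has an eigenvector in $\operatorname{Hom}_K(\tau,\pi)$. Abe, Henniart, Herzig and Vignéras [AHHV2] asked whether irreducible representations must be admissible, have a central character, or have a Hecke eigenvalue.

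### Previous results

For $\mathrm{GL}_2(\mathbb Q_p)$ over $\overline{\mathbb F}_p$ all three answers are positive [BL, Br, Be]. The first nonadmissible irreducible representations were constructed in [Le1, GS, GLS]. The best results to date are the following.

* Le [Le2] assumes $n\ge2$, $p>3$ and $k\neq\mathbb F_p$. He constructs irreducible representations without central character over countable $E\supset k$. He also realizes every division algebra of countable dimension as an endomorphism algebra. For $n>3$ he obtains examples with a central character but no Hecke eigenvalue.
* Le and Singh [LS] extend this to all $F\ne\mathbb Q_p$ when $p>7$ (and to $p=7$ when $n=2$).
* Huang [Hu] constructs nonadmissible irreducible representations of $\mathrm{GL}_2(F)$ for $p\geq5$ and $F\neq \mathbb Q_p$ totally ramified over $\mathbb Q_p$.
* Kozioł [Ko] deduces that every split reductive group other than a torus has a nonadmissible irreducible representation, if $p>3$ and $k\ne\mathbb F_p$, or if $p>7$ and $F\neq\mathbb Q_p$.

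These constructions start from diagrams for $\mathrm{GL}_2(F)$, and none applies to $F=\mathbb Q_p$ or to $p=2$. For $\mathrm{GL}_n(\mathbb Q_p)$ with $n\ge3$, certain universal supersingular representations are known to be nonadmissible [FLLMR], but they have infinite length.

### Results

**Theorem A.** *Let $p$ be any prime, let $n\ge2$, and suppose $(n,F)\neq(2,\mathbb Q_p)$.*

1. *If $E$ is countable, then $\mathrm{GL}_n(F)$ has an irreducible representation over $E$ without central character.*
2. *Suppose $E\supset k$ and $E\ne\mathbb F_2$. Let $D$ be a division $E$-algebra that is the union of an increasing sequence of finite-dimensional subalgebras. Then $\mathrm{GL}_n(F)$ has $2^{\aleph_0}$ pairwise nonisomorphic nonadmissible irreducible representations over $E$, each with a central character, a Hecke eigenvalue, and endomorphism algebra $D$.*
3. *Suppose $E\supset k$ is countable, $F\neq\mathbb Q_p$ and $n\geq3$. Then $\mathrm{GL}_n(F)$ has an irreducible representation over $E$ with a central character, with a transcendental endomorphism, and without a Hecke eigenvalue.*

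Together with [BL, Br, Be], part (1) gives a complete classification.

**Corollary.** *Over $\overline{\mathbb F}_p$, each of the following properties holds for all irreducible representations of $\mathrm{GL}_n(F)$ if and only if $n=1$ or $(n,F)=(2,\mathbb Q_p)$: being admissible; having only scalar endomorphisms; having a Hecke eigenvalue; having a central character.*

**Theorem B.** *Let $p$ be any prime and $\mathbf G$ a split connected reductive $F$-group that is not a torus. If $F=\mathbb Q_p$, suppose that some irreducible factor of its root system is not of type $A_1$, $B_2$ or $G_2$. Then $\mathbf G(F)$ has a nonadmissible irreducible representation over $E$. If $E$ is countable and the centre of $\mathbf G$ has positive dimension, it has one without central character.*

The new cases are $F=\mathbb Q_p$, for every $p$, and all remaining small primes. Theorem A(3) for $n=3$ is new for every $F$. The bound $n\geq3$ there is optimal for algebraically closed $E$, by [BL].

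In one respect [Le2, LS] go further: in their range of $(p,F)$ they allow arbitrary division algebras of countable dimension, which we do not obtain.

### Method

We use no diagrams. We show that a suitable compact induction $P$ has $P\oplus P$ as a subquotient (§§4–6). This allows us to impose infinitely many relations on $P$ while always keeping a copy of $P$ in reserve, so that the quotient never vanishes (§3).

## 2. Compact inductions

We assume $E\supset k$ unless stated otherwise.

Let $G=\mathbf G(F)$ with $\mathbf G$ split reductive over $\mathcal O$, and let $K=\mathbf G(\mathcal O)$. Fix opposite Borel subgroups $B=TN$ and $\bar B=T\bar N$. For $H\subset G$ put $H_0=H\cap K$. Write $N_r,\bar N_r$ for the congruence subgroups of level $r$. Put
$$\Lambda=\{\lambda(\varpi):\lambda\in X_*(T)\},\qquad \Lambda^+=\{t\in\Lambda: tN_0t^{-1}\subset N_0\},\qquad A=E[\Lambda^+].$$
Write $[t]\in E[\Lambda]$ for the basis element attached to $t$. Fix a strictly dominant $t_*\in\Lambda^+$ and put $X=[t_*]$, so that $E[\Lambda]=A[X^{-1}]$.

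For a representation $V$, the operators
$$\varphi_t v=\sum_{u\in N_0/tN_0t^{-1}}utv\qquad(t\in\Lambda^+)$$
define an action $a\mapsto\varphi_a$ of $A$ on $V^{N_0}$ commuting with $T_0$. Put $\varphi=\varphi_{t_*}$. Call $v\in V^{N_0}$ *free* if $\varphi_av\ne0$ for all $a\neq0$.

Let $Q=MU$ be a standard parabolic subgroup with opposite $\bar Q$, and let $\rho$ be a representation of $M$. For $w\in\rho$, let $f_w\in\operatorname{Ind}_{\bar Q}^G\rho$ be the function supported on $\bar QU_0$ with value $w$ on $U_0$. Then
$$\sum_{u\in U_0/gU_0g^{-1}}ugf_w=f_{gw}\qquad(g\in M,\ gU_0g^{-1}\subset U_0).\tag{2.1}$$
The $f_w$ generate $\operatorname{Ind}_{\bar Q}^G\rho$. Indeed, their $Q$-translates span the functions supported in the open cell, and translates of that cell cover $\bar Q\backslash G$.

Write $I(W)=\operatorname{Ind}_{\bar B}^GW$. For a character $\chi:T_0\to E^\times$, let $W_\chi$ be $E[\Lambda]$, with $T_0$ acting by $\chi$ and $t\in\Lambda$ by $[t]$. Put $I_\chi=I(W_\chi)$. Multiplication by $E[\Lambda]$ gives $G$-endomorphisms of $I_\chi$.

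By [CL], the $K$-span $\sigma_\chi$ of $f_1\in I_\chi$ is irreducible, and $\sigma_\chi^{N_0}=Ef_1$. For $\chi=1$ it is the Steinberg representation $\mathrm{St}$. Put $P_\chi=\operatorname{ind}_K^G\sigma_\chi$.

**Lemma 2.1.** *Let $\rho$ be a representation of $K$ and $C=\operatorname{ind}_K^G\rho$. The map $A\otimes\rho^{N_0}\to C^{N_0}$, $a\otimes v\mapsto\varphi_av$, is injective. Its image meets every nonzero subrepresentation of $C$ nontrivially. Every element of $C^{N_0}$ is sent into this image by a power of $\varphi$.*

*Proof.* Let $C^+$ be the span of the $ut\rho$ with $u\in N_0$ and $t\in\Lambda^+$. By the Iwasawa decomposition,
$$C^+=\bigoplus_{t\in\Lambda^+}\operatorname{ind}_{tN_0t^{-1}}^{N_0}(t\rho),\qquad (C^+)^{N_0}=\bigoplus_{t\in\Lambda^+}\varphi_t\rho^{N_0}\cong A\otimes\rho^{N_0}.$$
For each $y\in C$ we have $t_*^ry\in C^+$ for large $r$. This gives the last assertion. It also shows that a nonzero subrepresentation meets $C^+$ in a nonzero representation of the pro-$p$ group $N_0$, which has nonzero invariants. ∎

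**Lemma 2.2.** *The map $P_\chi\to I_\chi$ is injective. Its image is $A$-stable, and $I_\chi=\bigcup_rX^{-r}P_\chi$. Every nonzero subrepresentation of $P_\chi^{\,r}$ contains $aP_\chi$ for some nonzero $a\in A^r$.*

*Proof.* By (2.1), $\varphi_af_1=af_1=f_a$ for $a\in A$. Now use Lemma 2.1 for $\sigma_\chi$ and $\sigma_\chi^{\,r}$, and the fact that the $f_w$ generate $I_\chi$. ∎

In particular, **every finitely generated subquotient of $I_\chi$ is a subquotient of $P_\chi$.**

**Lemma 2.3.** *Suppose $T_0$ acts on $v\in V^{N_0}$ by $\chi$. For all large $r$ there is a $G$-map $P_\chi\to V$ with $f_1\mapsto\varphi^rv$. It is injective if $v$ is free.*

*Proof.* Take $t=t_*^r$ with $r\geq 1$ so large that $\bar N_0$ fixes $tv$. Then the group
$$K_t:=K\cap tKt^{-1}=\bar N_0T_0\,(tN_0t^{-1})$$
acts on $tv$ through $\chi$. The formula $f\mapsto\sum_{g\in K/K_t}f(g^{-1})\,gtv$ defines a $K$-map on $\sigma_\chi\subset\operatorname{Ind}_{K_t}^K\chi$. It sends $f_1$, whose support in $K$ is $K_tN_0$, to $\varphi_tv$. Apply Frobenius reciprocity and Lemma 2.1. ∎

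### Cited facts for $\mathrm{GL}_n$

Let $G=\mathrm{GL}_n(F)$, with simple roots $\alpha_i$. Let $t_i=\operatorname{diag}(\varpi,\dots,\varpi,1,\dots,1)$ have $i$ entries $\varpi$, and put
$$X_i=[t_i],\qquad \delta_i=X_i^2-X_{i-1}X_{i+1}=X_i^2\bigl(1-[\alpha_i^\vee(\varpi)]^{-1}\bigr).$$
Then $A=E[X_1,\dots,X_{n-1},X_n^{\pm1}]$. We take $X=X_1\cdots X_{n-1}$.

A weight $\tau$ is determined by two parameters: the character $\chi$ of $T_0$ on the line $\tau^{N_0}$, and the set $\Delta(\tau)$ of $i$ such that the $i$-th simple reflection stabilizes this line. We have $\Delta(\sigma_\chi)=\emptyset$.

Put $P(\tau)=\operatorname{ind}_K^G\tau$, and define $P_M$ similarly for a standard Levi subgroup $M$. Frobenius reciprocity and the isomorphism $\tau^{U_0}\cong\tau_{\bar U_0}$ give a canonical map
$$P(\tau)\to\operatorname{Ind}_{\bar Q}^GP_M(\tau^{U_0}).$$
Every $G$-map $y:P(\tau)\to\operatorname{Ind}_{\bar Q}^G\rho$ is the composite of this map with $\operatorname{Ind}(y_M)$, for a unique $M$-map $y_M:P_M(\tau^{U_0})\to\rho$.

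* **(H1)** [He1; He2, Lemma 2.14; HV, Theorem 4.5]. For $M=T$ the canonical map embeds $P(\tau)$ in $I_\chi$ and identifies $\operatorname{End}_GP(\tau)$ with $A$. For every $M$ the canonical map is $A$-linear.
* **(H2)** (Change of weight [He2, §6; AHHV1, IV.1].) If $i\in\Delta(\tau)$, there is a weight $\tau'$ with parameters $(\chi,\Delta(\tau)\setminus\{i\})$. Inside $I_\chi$ we have $X_iP(\tau)\subset P(\tau')$ and $\delta_iP(\tau')\subset P(\tau)$.
* **(H3)** [He2, Lemma 2.5, Theorem 3.1; HV, Theorem 4.5]. Suppose $\alpha_i$ is a root of $M$ for all $i\in\Delta(\tau)$. Then the canonical map becomes an isomorphism after inverting those $X_i$ for which $\alpha_i$ is not a root of $M$. Every weight of $M$ is $\tau^{U_0}$ for such a $\tau$.

All these objects are defined over $k$, so the statements hold for every $E\supset k$. Facts (H1) and (H2) also hold for $\mathrm{PGL}_n(F)$, with $X_n=1$. Iterating (H2) gives
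$$\Bigl(\prod_{i\in\Delta(\tau)}\delta_i\Bigr)P_\chi\subset P(\tau).\tag{2.2}$$

**Lemma 2.4.** *Let $G$ be $\mathrm{GL}_n(F)$ or $\mathrm{PGL}_n(F)$, and let $W$ be a representation of $T$ on which every $\delta_i$ is injective. Then every nonzero subrepresentation $Y\subset I(W)$ contains some $f_w\ne0$.*

*Proof.* Choose a weight $\tau\subset Y$. The resulting map $P(\tau)\to Y$ is the restriction of the map $I_\chi\to I(W)$ induced by a $T$-map $W_\chi\to W$, $1\mapsto w_0\ne0$. By (2.2) we can take $w=\prod_{i\in\Delta(\tau)}\delta_i\cdot w_0$. ∎

## 3. Self-similar representations

In this section $P$ is any nonzero cyclic representation of $G$, with generator $e$. We let $A\subset\operatorname{End}_G(P)$ be any commutative $E$-subalgebra that is a domain with fraction field $L$ purely transcendental over $E$. We assume:

> **(U)** For every $r$, every nonzero subrepresentation of $P^r$ contains $aP$ for some nonzero $a\in A^r$.

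Call $V$ *large* if $P$ is a subquotient of $V$. Call $P$ *self-similar* if it satisfies (U) and $P^2$ is a subquotient of $P$. In that case every $P^r$ is a subquotient of $P$.

By (U), maps $j_1,\dots,j_r\in\operatorname{Hom}_G(P,V)$ are $A$-linearly independent if and only if the map $P^r\to V$ that they define is injective. The $A$-rank of $\operatorname{Hom}_G(P,-)$ is subadditive in short exact sequences, by left exactness. Hence
$$\mu(V):=\sup\{r:P^r\text{ is a subquotient of }V\}$$
satisfies
$$\mu(V)\le\mu(V')+\mu(V/V')\qquad\text{for }V'\subset V.\tag{3.1}$$
In particular, if $V$ is large, then so is $V'$ or $V/V'$.

Let $D$ be a finite-dimensional division $E$-algebra. A *$D$-representation* is a representation $V$ with an $E$-algebra map $D\to\operatorname{End}_G(V)$. Subrepresentations are not assumed to be $D$-stable.

Call $j_1,\dots,j_r:P\to V$ *$D$-independent* if they induce an injection $(D\otimes P)^r\to V$. Equivalently, they are linearly independent over $D\otimes_EL$ in $\operatorname{Hom}_G(P,V)\otimes_AL$. Since $L$ is purely transcendental, $D\otimes_E L$ is a division algebra. So a single injective map is $D$-independent.

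**Lemma 3.1.** *Let $P$ be self-similar, $V$ a $D$-representation, and $Y\subset V$ a large subrepresentation.*

1. *$V$ has a $D$-equivariant quotient in which $Y$ has nonzero image and in which every nonzero subrepresentation contains a copy of $P$.*
2. *For every $r$, some $D$-equivariant quotient of $V$ receives $D$-independent maps $j_0,\dots,j_r$ with values in the image of $Y$.*
3. *(Gluing.) Let $j_0,\dots,j_r:P\to V$ be $D$-independent, let $u_1,\dots,u_r\in\operatorname{Hom}_G(P,V)$ be $A$-torsion, and let $a_1,\dots,a_r\in A$ be nonzero. Then $j_0$ remains injective modulo $\sum_{i\geq1}D(j_ia_i-u_i)(P)$.*

*Proof.* (1) Choose $Y''\subset Y'\subset Y$ with $Y'/Y''\cong P$. Choose a subrepresentation $Z\subset V$ maximal with $Z\cap Y'=Y''$. Then $P$ is essential in $V/Z$.

Let $d_1,\dots,d_s$ be a basis of $D$. The kernel of $V\to(V/Z)^s$, $x\mapsto(d_ix)_i$, is $\{x:Dx\subset Z\}$. It is $D$-stable and does not contain $Y$. Since $P^s$ is essential in $(V/Z)^s$, the image has the required property by (U).

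(2) After applying (1), there is an injection $j:P\to Y$, and hence an injection $D\otimes P\to V$. Choose $P''\subset P$ such that $P/P''$ contains $P^{r+1}$, and divide by $Dj(P'')$.

(3) The $u_i$ vanish in $\operatorname{Hom}_G(P,V)\otimes_AL$. So $j_0$ and the $j_ia_i-u_i$ are $D$-independent. ∎

We refer to the quotient in (3) as *imposing the relations $j_ia_i=u_i$*.

A *seed* is a large quotient of $P$ by a nonzero subrepresentation. A self-similar $P$ has seeds: take a quotient containing $P^2$ and divide by one summand.

For any quotient of a seed, write $q$ for the quotient map from $P$, and put $v=q(e)$. By (U) there is a nonzero $h\in A$ with $qh=0$. Thus $q$ is torsion.

**Proposition 3.2.** *Let $P$ be self-similar and $\Sigma\subset A\setminus\{0\}$ countable. Every seed has an irreducible quotient $\pi$ such that $q$ is divisible in $\operatorname{Hom}_G(P,\pi)$ by every element of $\Sigma$, and $\operatorname{Hom}_G(P,\pi)$ has infinite dimension over $\operatorname{End}_G(\pi)$. In particular, $\pi$ is not admissible.*

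*Proof.* Add all powers of $h$ to $\Sigma$. For each $a\in\Sigma$ in turn, apply Lemma 3.1(2) with $D=E$ and $r=1$, and impose $j_1a=q$. This gives a sequence of large quotients. The generator $v$ is nonzero in each of them, hence in their direct limit. Let $\pi$ be an irreducible quotient of this nonzero cyclic representation.

For every $r$ there is $j:P\to\pi$ with $jh^r=q\neq0$ and $jh^{r+1}=0$. Then $j,jh,\dots,jh^r$ are linearly independent over $\operatorname{End}_G(\pi)$. Finally, evaluation at $e$ embeds $\operatorname{Hom}_G(P,\pi)$ in the invariants of any compact open subgroup fixing $e$. ∎

To control endomorphisms we need a specialization property.

> **(Sp)** For any $a_0,\dots,a_r\in A$, not all zero, there are subrepresentations $P',P''\subset P$, a $G$-map $u:P'\to P/P''$ with large image, and scalars $c_0,\dots,c_r\in E$, not all zero, such that $a_iy\bmod P''=c_iu(y)$ for all $i$ and all $y\in P'$.

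**Proposition 3.3.** *Let $E$ be countable, and let $P$ be self-similar and satisfy* (Sp)*. Let $D$ be the union of finite-dimensional division algebras $E=D_0\subset D_1\subset\cdots$. Every seed has $2^{\aleph_0}$ nonisomorphic irreducible nonadmissible quotients with endomorphism algebra $D$.*

*Proof.* A *stage* is a large quotient $V$ of the seed, together with an action of some $D_s$. A *refinement* of $V$ is a stage for some $s'\ge s$ that is a $D_s$-equivariant quotient of $V$. The direct limit $\pi$ of a sequence of refinements is nonzero, because $v$ never vanishes. We show that each of the following can be achieved by refining any given stage.

(a) *A given large subrepresentation $Y$ surjects onto the refinement.* Take $j_0,j_1$ with values in $Y$ by Lemma 3.1(2), and impose $j_1=q$.

(b) *The index $s$ increases.* Let $d_1,\dots,d_r$ be an $E$-basis of $D_{s+1}$. Apply Lemma 3.1(2) to $D_{s+1}\otimes_{D_s}V$ with $Y=1\otimes V$, and impose $j_i=d_iq$ for $1\le i\le r$. The result is large. It is generated under $G$ by the $d_iv$, which now lie in the image of $V$. So it is a quotient of $V$.

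(c) *For a given $x\in P$, the vector $q(x)$ is zero or a generator.* Apply Lemma 3.1(1). If $q(x)\ne0$, it generates a large subrepresentation, and (a) applies.

(d) *For a given $x\in P$, any $\Psi\in\operatorname{End}_G(\pi)$ with $\Psi v=q(x)$ lies in $D$, whatever the later refinements are.*

Apply Lemma 3.1(1). Suppose some $\gamma\in E[G]$ kills $v$ but not $q(x)$. Make $\gamma q(x)$ a generator by (a). Then no such $\Psi$ exists.

Otherwise there is $\psi\in\operatorname{End}_G(V)$ with $\psi v=q(x)$, and any such $\Psi$ is induced by $\psi$. Choose an injection $j:P\to V$.

If $j$ and $\psi j$ are $D_s$-independent, divide by $D_sj(P)$. The map $\psi j$ stays injective, and by (a) we make it surjective. Since now $j=0$, no such $\Psi$ exists.

If they are dependent, then
$$\psi ja_0=\sum_{i\geq1}d_i\,j\,a_i,$$
where $a_i\in A$, $a_0\neq0$, and the $d_i$ form an $E$-basis of $D_s$. Take $P',P'',u,c_i$ from (Sp), and divide by $D_sj(P'')$. Then $j$ induces an injection on $P/P''$, so $ju$ has large image. Make $ju$ surjective by (a). The displayed identity now gives $c_0\Psi=\sum_{i\ge1}c_id_i$ on $\pi$. Not all $c_i$ vanish, so $c_0\ne0$ and $\Psi\in D_s$.

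(e) *The map $q$ is divisible by a given power of $h$.* Obtain $j_0,j_1$ from Lemma 3.1(2) and impose $j_1h^r=q$.

The set $P$ is countable, so we can carry out all these tasks in one sequence, with (b) performed infinitely often. The limit $\pi$ has a $D$-action by (b) and is irreducible by (c). Its endomorphism algebra is $D$ by (d). It is nonadmissible by (e), as in Proposition 3.2.

Between consecutive tasks, obtain $j_0,j_1$ from Lemma 3.1(2) and impose either $j_1=0$ or $j_1=q$. A fixed lift of $j_1(e)$ to $P$ dies in $\pi$ in the first case and survives in the second. This produces $2^{\aleph_0}$ different kernels of $P\to\pi$. Each $\pi$ is countable, so each isomorphism class accounts for only countably many kernels. ∎

## 4. Free vectors in $I_\chi/P_\chi$

For a closed subgroup $N'\subset N$ and a representation $V$ of $N'$, put
$$J^i_{N'}(V)=\varinjlim_H H^i(H,V).$$
Here $H$ runs through the compact open subgroups of $N'$, and the transition maps are corestrictions. Write $J^i=J^i_N$.

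This is a variant of the functors of Emerton [Em] and Heyer [Hey]. The computations in this section are modelled on theirs and on those of Hauseux [Ha]. We give proofs because our representations are not admissible and $F$ may have characteristic $p$.

The $J^i$ form a cohomological $\delta$-functor commuting with filtered direct limits. If $V$ is a representation of $B$, then $T$ acts on $J^i(V)$ by conjugation. In degree zero,
$$J^0(V)=V^{N_0}[\varphi^{-1}],$$
with $t\in\Lambda^+$ acting by $\varphi_t$.

**Lemma 4.1.** *There is a natural isomorphism $J^i(\operatorname{ind}_{N'}^NW)\cong J^i_{N'}(W)$.*

*Proof.* For $H\subset N$ compact open, let $V_H=\operatorname{Ind}_{N'\cap H}^HW$ be the space of functions supported on $N'H$. The left side equals $\varinjlim_H H^i(H,V_H)$. Restriction followed by evaluation at $1$ identifies $H^i(H,V_H)$ with $H^i(N'\cap H,W)$.

For $H\subset H'$, apply the double coset formula to $\operatorname{res}^{H'}_{N'\cap H'}\circ\operatorname{cor}_H^{H'}$. Only the trivial double coset survives evaluation at $1$. So the transition maps become corestrictions. ∎

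Since $P_\chi|_N=\bigoplus_{t\in\Lambda}\operatorname{ind}_{tN_0t^{-1}}^N(t\sigma_\chi)$, we obtain an isomorphism of $T$-representations
$$J^i(P_\chi)=E[\Lambda]\otimes H^i(N_0,\sigma_\chi).\tag{4.1}$$

The Bruhat filtration of $I_\chi|_B$ has graded pieces $\operatorname{ind}_{N_w}^NW_\chi^w$, indexed by the Weyl group. Here $N_w=N\cap w^{-1}\bar Nw$ is a product of $\ell(w)$ root groups and acts trivially on the $w$-twist $W_\chi^w$. The piece for $w=1$ is a subrepresentation. By Lemma 4.1, $J^i$ of the piece for $w$ is $W_\chi^w\otimes J^i_{N_w}(E)$.

**Lemma 4.2.**

1. *For $w=1$, $J^0_{N_w}(E)=E$ and the higher groups vanish. For $w\neq1$, $J^0_{N_w}(E)=0$.*
2. *Let $w=s_\alpha$ be a simple reflection. If $F\neq\mathbb Q_p$, then $J^1_{N_w}(E)=0$. If $F=\mathbb Q_p$, it is a line on which $T_0$ acts by $\alpha^{-1}$ modulo $p$.*
3. *If $F=\mathbb Q_p$ and $\ell(w)\geq2$, then $J^1_{N_w}(E)=0$.*

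*Proof.* (1) On $H^0$, corestriction is multiplication by the index, which is a power of $p$.

(2) Here $N_w\cong F$. Corestriction from $\varpi^{-r}\mathcal O$ to $\varpi^{-r-s}\mathcal O$ sends a homomorphism $c$ to $x\mapsto c(|k|^sx)$. If $F\ne\mathbb Q_p$, then $|k|^s\varpi^{-s}\in p\mathcal O$ for large $s$, so this map is zero. If $F=\mathbb Q_p$, it is bijective.

(3) The group $H=N_w\cap K$ is an iterated extension of $\ell(w)$ copies of $\mathbb Z_p$, hence a Poincaré group of dimension $\ell(w)$ (see [Se, I.4.5]). Corestriction on $H^1(-,\mathbb F_p)$ from $t_*^sHt_*^{-s}$ to $H$ is therefore dual to restriction on $H^{\ell(w)-1}$. The group $H^{\ell(w)-1}(H,\mathbb F_p)$ is finite and has positive degree, so this restriction vanishes for large $s$. Now conjugate by powers of $t_*^{-1}$. ∎

By (4.1) and Lemma 4.2(1), both $J^0(P_\chi)$ and $J^0(I_\chi)$ are free over $E[\Lambda]$ on $f_1$. Hence
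$$J^0(I_\chi/P_\chi)=\ker\bigl(J^1(P_\chi)\to J^1(I_\chi)\bigr).\tag{4.2}$$

## 5. The group $\mathrm{PGL}_2(F)$ for $F\ne\mathbb Q_p$

Here $A=E[X]$. That $P_\chi/XP_\chi$ can have nonsupersingular constituents was observed in [Mo]. We need the following stronger statement.

**Proposition 5.1.** *For some $\chi$, the representation $P_\chi$ is self-similar and satisfies* (Sp)*, and $P_\chi/XP_\chi$ is large.*

*Proof.* We first show that for every $\chi$ there are characters $\chi_1,\chi_2$ such that:

* (i) $P_{\chi_1}$ is a subquotient of $P_\chi/XP_\chi$;
* (ii) $(P_{\chi_1}/XP_{\chi_1})\oplus P_{\chi_2}$ is a subquotient of $P_\chi$.

*Step 1: $\dim H^1(N_0,\sigma_\chi)\geq2$.* If $F$ has characteristic $p$, then $N_0\cong k\times N_1$. The infinite-dimensional space $\operatorname{Hom}_{\rm cont}(N_1,\sigma_\chi^{N_0})$ then embeds in $H^1$.

Otherwise $N_0\cong\mathbb Z_p^d$ with $d\geq2$. Since $\sigma_\chi^{N_0}$ is a line, the dual of $\sigma_\chi$ is $E[[N_0]]/\mathfrak a$ for an ideal $\mathfrak a$ of finite codimension. Then $\dim H^1$ is the minimal number of generators of $\mathfrak a$. This is at least $d$, by Krull's height theorem.

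*Step 2: proof of (i).* Put $V=I_\chi/P_\chi$. By §4,
$$J^0(V)=E[\Lambda]\otimes H^1(N_0,\sigma_\chi).$$
The irreducible representations of $T_0$ are characters, so $H^1$ has a two-dimensional $T_0$-stable subspace. After applying a high power of $\varphi$, it lifts to a two-dimensional $T_0$-stable subspace $W\subset V^{N_0}$. The map $A\otimes W\to V^{N_0}$ is injective.

Choose a basis $w_1,w_2$ of $W$ such that $T_0$ acts by a character $\chi_1$ on $Ew_1$ and by $\chi_2$ on $W/Ew_1$. By Lemma 2.3, $P_{\chi_1}$ embeds in $V$, hence in some $X^{-r}P_\chi/P_\chi$. Now (3.1), for $P=P_{\chi_1}$, gives (i).

*Step 3: proof of (ii).* Choose $s\geq1$ such that $\bar N_s$ fixes $W$. Put $\Gamma=\bar N_sT_0N_0$ and $C=\operatorname{ind}_\Gamma^GW$. There is an exact sequence
$$0\to C_1\to C\to C_2\to0,\qquad C_i=\operatorname{ind}_\Gamma^G\chi_i.$$
The kernel $\Gamma'$ of the action of $\Gamma$ on $W$ has an Iwahori factorization, so $\varphi$ acts on $\Gamma'$-invariants as the Hecke operator $[\Gamma't_*\Gamma']$. It also commutes with $T_0$. Thus $w\mapsto\varphi w$ for $w\in W\subset C$ extends to an endomorphism $\Theta$ of $C$ preserving $C_1$.

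Let $b_i:C_i\to P_{\chi_i}$ be the surjection $w_i\mapsto f_1$. It satisfies $b_i\Theta=Xb_i$. For large $r$, Lemma 2.3 gives maps $a_i:P_{\chi_i}\to C_i$ with $a_ib_i=\Theta^r$.

Let $\beta:C\to V$ be the $G$-map with $\beta(w)=\varphi^rw$ for $w\in W$. Its restriction to $C_1$ is $j_1b_1$, where $j_1:P_{\chi_1}\to V$ is the injection $f_1\mapsto\varphi^rw_1$. Put $V_1=j_1(P_{\chi_1})$.

The vector $w_2$ is free in $V/V_1$. Indeed, if $\varphi_aw_2\in V_1$, then by Lemma 2.1 some $\varphi^l\varphi_aw_2$ lies in $\varphi_Aw_1$, which forces $a=0$. So the map $C_2\to V/V_1$ induced by $\beta\Theta^r$ has the form $j_2b_2$ with $j_2$ injective.

Put $V_2=\beta\Theta^{r+1}(C)$. Its image in $V/V_1$ is $j_2(XP_{\chi_2})\cong P_{\chi_2}$.

Suppose $\beta\Theta^{r+1}x\in V_1$. Then $b_2$ kills the image of $x$ in $C_2$, so $\Theta^rx\in C_1$. Hence
$$\beta\Theta^{r+1}x=j_1(Xb_1\Theta^rx).$$
Thus $V_1\cap V_2\subset j_1(XP_{\chi_1})$, and
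$$(V_1+V_2)/j_1(XP_{\chi_1})\cong(P_{\chi_1}/XP_{\chi_1})\oplus P_{\chi_2}.$$
This is a finitely generated subquotient of $I_\chi$, which proves (ii).

*Step 4: conclusion.* Write $\chi'\preceq\chi$ if $P_{\chi'}$ is a subquotient of $P_\chi$. This is a preorder on a finite set. Choose $\chi$ minimal, so that $\chi'\preceq\chi$ implies $\chi\preceq\chi'$, and take $P=P_\chi$.

By (i), $P/XP$ is large. By minimality, and by (i) applied to $\chi_1$, both summands in (ii) are large. So $P$ is self-similar.

For (Sp), write $a_i\equiv c_iX^l \pmod{X^{l+1}}$ with not all $c_i$ zero. Take $P'=P$, $P''=X^{l+1}P$ and $u=X^l$. ∎

## 6. The group $\mathrm{PGL}_3(\mathbb Q_p)$

Put $P=P_1=P(\mathrm{St})$ and $I=I_1$, and let $S=\operatorname{ind}_K^G\mathbf 1\subset I$. Here
$$A=E[X_1,X_2],\qquad X=X_1X_2,\qquad \delta_1=X_1^2-X_2,\qquad\delta_2=X_2^2-X_1.$$
Put $\mathfrak m=(X_1,X_2)$ and $\delta=\delta_1\delta_2$. By (2.2) and Lemma 2.2 there is an integer $r_0\ge 0$ with
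$$\delta P\subset S\subset X^{-r_0}P.\tag{6.1}$$
Hence $S$ satisfies (U), and "large" has the same meaning for $S$ as for $P$.

The involution $\iota(g)=w_0\,{}^tg^{-1}w_0$, with $w_0$ the longest Weyl element, preserves $K$, $B$ and $\bar B$ and exchanges $t_1$ and $t_2$. The map $f\mapsto\iota\circ f\circ\iota$ is an automorphism of $I$ that is $\iota$-semilinear for $G$ and $A$. It preserves $P$ and $S$.

**Proposition 6.1.** *Both $P$ and $S$ are self-similar and satisfy* (Sp)*. At least one of $P/\mathfrak mP$ and $S/\mathfrak mS$ is large.*

Let $\theta=\alpha_1+\alpha_2$. We regard roots as characters of $T_0$ by reduction modulo $p$.

**Lemma 6.2.** *$P_{\theta^{-1}}$ embeds in the subrepresentation $(I/P)[\mathfrak m]$ of vectors killed by $\mathfrak m$.*

*Proof.* We have $\mathrm{St}|_{B_0}=\operatorname{Ind}_{T_0N_1}^{B_0}\mathbf 1$, so $H^1(N_0,\mathrm{St})=\operatorname{Hom}_{\rm cont}(N_1,E)$. The group $N_1$ is topologically generated by three elements, and $N_1/N_2\cong\mathbb F_p^3$. By (4.1), $J^1(P)$ is free of rank three over $E[\Lambda]$, with $T_0$-characters $\alpha_1^{-1},\alpha_2^{-1},\theta^{-1}$.

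By Lemma 4.2 and the Bruhat filtration, $J^1(I)$ is free of rank two, with $T_0$-characters $\alpha_1^{-1},\alpha_2^{-1}$.

Let $L=\operatorname{Frac}E[\Lambda]$, and form tensor products using the action of $\Lambda\subset T$. The representation $I$ is the direct limit of copies of $P$ under multiplication by $X$. So $L\otimes J^1(I)$ is the direct limit of the finite-dimensional space $L\otimes J^1(P)$ under an endomorphism. Hence $L\otimes J^1(P)\to L\otimes J^1(I)$ is surjective. By (4.2), $J^0(I/P)$ is torsion-free of rank one, and $T_0$ acts on it by $\theta^{-1}$.

The $G$-endomorphisms $X_1,X_2$ of $I/P$ act on the line $L\otimes J^0(I/P)$ by elements of $L$. Their product is locally nilpotent on $I/P$, so one of these elements is zero. By the symmetry $\iota$, both are zero.

Take $y\in(I/P)^{N_0}$ with nonzero image in $J^0(I/P)$. For large $r$, the vector $\varphi^ry$ is free, has $T_0$-character $\theta^{-1}$, and is killed by the endomorphisms $X_1,X_2$. Apply Lemma 2.3. ∎

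**Lemma 6.3.** *$P_{\theta^{-1}}$ is large.*

*Proof.* If $p=2$, then $\theta$ is trivial on $T_0$ and there is nothing to prove. Let $p\geq3$.

Let $R_d$ be the part of bidegree $(d,d)$ of the domain
$$E[x_1,x_2,x_3,y_1,y_2,y_3]/(\omega),\qquad \omega=\sum x_iy_i.$$
View $x$ as the first row of $g\in\mathrm{GL}_3$ and $y$ as the last column of $g^{-1}$. Under right translation, $R_d$ is the dual Weyl module of highest weight $d\theta$. In particular $R_{p-1}=\mathrm{St}$.

Multiplication by $x_1y_3$ embeds $R_{p-2}$ in $R_{p-1}$, equivariantly for $N_0$. So $R_{p-2}^{N_0}$ is the line spanned by $(x_1y_3)^{p-2}$.

Evaluation on $\mathrm{PGL}_3(\mathbb F_p)$ gives a $K$-map $R_{p-2}\to I_{\theta^{-1}}$, because $\theta^{p-2}=\theta^{-1}$ on $T_0$. It sends $(x_1y_3)^{p-2}$ to $f_1$, because $x_1y_3$ vanishes off the big cell and equals $1$ on $N$. By Lemma 2.1, $\operatorname{ind}_K^GR_{p-2}$ embeds in $I_{\theta^{-1}}$, hence in $P_{\theta^{-1}}$.

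It remains to show that $R_{p-2}$ has a trivial quotient, for then $S$ is a subquotient of $P_{\theta^{-1}}$. The invariant operator $\Box=\sum\partial_{x_i}\partial_{y_i}$ satisfies
$$\Box(\omega f)=(2a+3)f+\omega\,\Box f$$
for polynomials $f$ of bidegree $(a,a)$. By induction,
$$\Box^d(\omega f)=d(d+2)\,\Box^{d-1}f$$
for $f$ of bidegree $(d-1,d-1)$. So $\Box^{p-2}$ descends to an invariant linear form on $R_{p-2}$. Its value on $(x_1y_1)^{p-2}$ is $((p-2)!)^2\ne0$. ∎

The next lemma is a case of a freeness theorem of Große-Klönne [GK]. We include a short proof.

**Lemma 6.4.** *$S$ is a free $A$-module.*

*Proof.* First, $X_i$ acts on $S=E[G/K]$ as the Hecke operator of $Kt_iK$. To see this, apply that operator to the generator of $S\subset I$, the function equal to $1$ on $K$. The projective plane $Kt_iK/K$ is the union of the $\bar N_0$-orbits of the three Weyl conjugates of $t_i$. These orbits have sizes $1$ (for $t_i$ itself), $p$ and $p^2$. So the resulting $K$-invariant function has value $[t_i]$ at $1$.

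For $s=t_1^at_2^b\in\Lambda^+$, let $S_s=E[KsK/K]$, and give it degree $a+b$. Identify $S_s$ with the space of functions on $K/K_s$, where
$$K_s=K\cap sKs^{-1}=\{g\in K:\ p^a\mid g_{12},\ \ p^b\mid g_{23},\ \ p^{a+b}\mid g_{13}\}.$$
In the Hecke algebra over $\mathbb Z$, the product $[KsK][Kt_iK]$ equals $[Kst_iK]$ plus terms of lower degree. So on $\operatorname{gr}S=\bigoplus_s S_s$, the operator $X_i$ is the pullback $S_s\hookrightarrow S_{st_i}$ along $K/K_{st_i}\to K/K_s$.

The groups $K_{st_1}$ and $K_{st_2}$ generate $K_s$. Indeed, together they contain $\bar B_0$, the $(1,2)$ root group of level $a$, and the $(2,3)$ root group of level $b$. Commutators of the last two give the $(1,3)$ root group of level $a+b$.

Therefore $S_{st_1}\cap S_{st_2}=S_s$ inside $S_{st_1t_2}$. It follows that $X_1,X_2$ is a regular sequence on $\operatorname{gr}S$. This module is graded in nonnegative degrees, so it is free. A homogeneous basis lifts to a basis of $S$. ∎

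*Proof of Proposition 6.1.* Call an $A[G]$-module *special* if it has an $A[G]$-subquotient that is large and killed by $\mathfrak m$. By (3.1), any finite $A[G]$-filtration of a special module has a special graded piece.

For nonzero $h\in\mathfrak m$, multiplication by $h$ embeds $(I/P)[\mathfrak m]$ in $P/hP$. By Lemmas 6.2 and 6.3,
$$P/hP\text{ is special for every nonzero }h\in\mathfrak m.\tag{6.2}$$
By (6.1), $\delta P/\delta X_1P$ is a subquotient of $S/\delta X_1X^{r_0}S$. Hence $S/h_0S$ is special for some
$$h_0\in\{X_1,\ X_2,\ \delta_1,\ \delta_2\}.$$

*Self-similarity.* The polynomial $h_1=\iota(h_0)$ is coprime to $h_0$, and $S/h_1S$ is large by symmetry. Lemma 6.4 gives $h_0S\cap h_1S=h_0h_1S$, so
$$(h_0S+h_1S)/h_0h_1S\cong S/h_1S\oplus S/h_0S.$$
Thus $S$ is self-similar. By (6.1), so is $P$.

*Property* (Sp)*.* We have $A/(h_0)=E[\xi]$ for a suitable $\xi\in\{X_1,X_2\}$. Given $a_0,\dots,a_r$, not all zero, write
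$$a_i=h_0^sa_i',\qquad a_i'\equiv c_i\xi^l\pmod{(h_0,\xi^{l+1})},$$
with not all $c_i$ zero. Choose $A[G]$-submodules $h_0S\subset Y''\subset Y'\subset S$ such that $Y'/Y''$ is large and killed by $\mathfrak m$. Take
$$P'=Y',\qquad P''=h_0^s(\xi^lY''+h_0S),\qquad u=h_0^s\xi^l.$$
By Lemma 6.4, the image of $u$ in $S/P''$ is isomorphic to $Y'/Y''$. This proves (Sp) for $S$. It follows for $P$, since $S$ embeds $A$-linearly in $P$.

*The last assertion.* Let $h=X_1-X_2$, which is coprime to $X\delta$. We claim that $P/\mathfrak aP$ or $S/\mathfrak aS$ is special for some ideal $\mathfrak a$ of finite codimension.

The cokernel of $X^{r_0}:S/hS\to P/hP$ is killed by $(h,X^{r_0}\delta)$. If it is special, the claim holds. Otherwise $S/hS$ is special by (6.2). Let $Y'/Y''$ be a large $A[G]$-subquotient of $S/hS$ killed by $\mathfrak m$. Since $S/hS$ is free over $A/(h)$, we have $Y''\neq0$.

Multiplication by $X\delta$ is injective on $S/hS$, and $S$ and $I$ agree after inverting $X\delta$. So $S/hS$ embeds in $I/hI=I(W_1/hW_1)$. By Lemma 2.4, $Y''$ contains some $f_w\neq0$. After multiplying by a power of $X$, we may assume that $w$ is the image of some $a\in A\setminus(h)$.

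Then $Y''$ contains the image of $aP$, hence contains $aX^{r_0}(S/hS)$. So $S/(h,aX^{r_0})S$ is special, and the claim is proved.

The $\mathfrak m$-primary component of this special module $P/\mathfrak aP$ or $S/\mathfrak aS$ is large. It has a finite filtration by quotients of $P/\mathfrak mP$, respectively $S/\mathfrak mS$. Apply (3.1). ∎

## 7. Proofs of the theorems

Put $m=2$ if $F\neq\mathbb Q_p$, and $m=3$ if $F=\mathbb Q_p$. A prime denotes objects attached to $\mathrm{PGL}_m(F)$. Let $\mathfrak m=(X_1,\dots,X_{m-1})\subset A'$.

Propositions 5.1 and 6.1 give a weight $\tau$ of $\mathrm{PGL}_m(F)$, with character $\chi$, such that:

* $P'_\chi$ and $P'(\tau)$ are self-similar;
* $P'(\tau)$ satisfies (Sp);
* $P'(\tau)/\mathfrak mP'(\tau)$ is large.

### Proof of Theorem B and Theorem A(1)

By hypothesis, $G=\mathbf G(F)$ has a standard parabolic subgroup $Q=MU$ whose Levi factor has root system $A_{m-1}$. Let $\nu:M\to\mathrm{PGL}_m(F)$ be the map to its adjoint group. Put $P=P_{\chi\circ\nu}$ and $I=I_{\chi\circ\nu}$, formed for $G$. We first show that **$P$ is self-similar**.

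The valuation defines a homomorphism $M\to\Xi:=\operatorname{Hom}(X^*(M),\mathbb Z)$. Consider the exact functor
$$\Phi(V)=\operatorname{Ind}_{\bar Q}^G(\nu^*V\otimes E[\Xi]).$$
The map $\Lambda\to\Lambda'\times\Xi$ is injective, with cokernel of some finite order $d$. Also $\nu$ identifies the flag varieties of $M$ and $\mathrm{PGL}_m(F)$. Therefore
$$\Phi(I'_\chi)=I(W'_\chi\otimes E[\Xi])\cong I^d.$$

By Lemma 2.2, the nonzero subrepresentation $\Phi(P'_\chi)$ of $I^d$ contains a copy of $P$. Since $(P'_\chi)^{d+1}$ is a subquotient of $P'_\chi$, we get $\mu(I^d)\geq d+1$. By (3.1), $\mu(I)\geq2$. So $P$ is self-similar.

Proposition 3.2 now gives a nonadmissible irreducible quotient $\pi$ of $P$.

Suppose that $E$ is countable and the centre has positive dimension. Choose a central element $z\in\Lambda\setminus\{1\}$. It acts on $P$ as $[z]\in A$. Let $\Sigma$ be the set of nonzero polynomials in $[z]$. The nonzero map $q:P\to\pi$ is divisible by each of them, so no nonzero polynomial in $z$ vanishes on $\pi$. In particular, $\pi$ has no central character.

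Finally, let $E$ be any field of characteristic $p$, and construct $\pi$ over a finite extension $E_1$ of $E$ containing $k$. Then $\pi$ is finitely generated over $E[G]$, so it has an irreducible $E[G]$-quotient $\pi_0$. By irreducibility, $\pi$ embeds in $\operatorname{Hom}_E(E_1,\pi_0)$, a finite sum of copies of $\pi_0$. So $\pi_0$ inherits both properties.

Theorem A(1) is the case $\mathbf G=\mathrm{GL}_n$. ∎

### Proof of Theorem A(2)

Suppose first that $E$ is countable. Let $M=\mathrm{GL}_m(F)\times(F^\times)^{n-m}$. Since $E\ne\mathbb F_2$, there is an unramified character $\eta=\eta_{m+1}\boxtimes\dots\boxtimes\eta_n$ with $\eta_i\neq\eta_{i+1}$ for all $i$. Now put
$$\Phi(V)=\operatorname{Ind}_{\bar Q}^G(V\boxtimes\eta),\qquad P=\Phi(P'(\tau)),$$
with $A'$ acting on $P$ by functoriality.

The centre of $M$ acts by a character on $V\boxtimes\eta$. So (2.1) shows that $f_w$ generates $\Phi(V)$ whenever $w$ generates $V$. In particular, $P$ is cyclic.

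We check (U) for $(P,A')$. Using a power of $X'$, embed $P'(\tau)$ in $P'_\chi$. Then
$$P^r\subset\Phi(I'_\chi)^r=I(W^r),\qquad W=W'_\chi\boxtimes\eta.$$
The element $\alpha_i^\vee(\varpi)$ acts on the domain $W=E[\Lambda']$ by $c[\lambda]$, where $\lambda\ne1$ if $i\le m$, and $c\neq1$ if $i>m$. So every $\delta_i$ is injective on $W$.

By Lemma 2.4, a nonzero subrepresentation of $P^r$ contains $f_w$ for some nonzero $w\in W^r$. After applying a power of $\varphi_{t_1\cdots t_{m-1}}$, we may assume $w\in(A')^r$. The subrepresentation then contains $w\Phi(P'_\chi)\supset wP$. This proves (U).

Since $\Phi$ is exact and $E$-linear, $P$ is self-similar and satisfies (Sp), and $\Phi(P'(\tau)/\mathfrak mP'(\tau))$ is a seed. By (H3), this seed has the form $P(\tilde\tau)\otimes_AE$ for a weight $\tilde\tau$ of $\mathrm{GL}_n(F)$ and a homomorphism $A\to E$. So its irreducible quotients have a Hecke eigenvalue and a central character. Proposition 3.3 completes the proof for countable $E$.

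For general $E$, write $D=D^\circ\otimes_{E^\circ}E$, where $E^\circ\subset E$ is countable and $(E^\circ,D^\circ)$ satisfies the hypotheses. This is possible because $D$ has countably many structure constants. Let $\pi^\circ$ be a representation constructed for $(E^\circ,D^\circ)$, and put $\pi=\pi^\circ\otimes_{E^\circ}E$. Since $\pi^\circ$ is cyclic, $\operatorname{End}_{E[G]}(\pi)=D$.

As an $E^\circ[G]$-module, $\pi$ is a direct sum of copies of $\pi^\circ$. So any nonzero subrepresentation contains the image of a nonzero $E^\circ[G]$-map $\pi^\circ\to\pi$. It therefore contains the image of a nonzero element of $D$, and so equals $\pi$. Thus $\pi$ is irreducible, and it determines $\pi^\circ$ up to isomorphism. The other properties are preserved by extension of scalars. ∎

### Proof of Theorem A(3)

We refine the parabolic induction argument of [Le2]. Let $z=\varpi\cdot 1\in\mathrm{GL}_2(F)$, and let $R^+\subset E[\mathrm{GL}_2(F)]$ be the span of the integral matrices. Then $E[\mathrm{GL}_2(F)]=R^+[z^{-1}]$.

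Take the self-similar representation $P$ of $\mathrm{GL}_2(F)$ from the proof of Theorem B, and a seed receiving independent maps $j_0,j_1$. Write $j_1(e)=z^{-s}\gamma v$ with $\gamma\in R^+$. Imposing $j_1[z]^{s+1}=q$ gives a seed in which $z^{-1}v\in R^+v$.

Apply Proposition 3.2 to this seed, with $\Sigma$ as in the proof of Theorem B. We obtain an irreducible $\pi$ such that $C=E(z)\subset\operatorname{End}(\pi)$ is a rational function field and $\pi$ is not admissible over $C$. It has two further properties.

(i) *$\pi$ is irreducible over $R^+$.* For $w\neq0$ we have $z^sv\in R^+w$ for some $s$. Since $z^{-1}v\in R^+v$, it follows that $z^{-l}v\in R^+w$ for all $l\geq0$.

(ii) *For every $\lambda\in C^\times$ and every weight $\sigma$, the operator $X_1-\lambda$ is injective on $\operatorname{Hom}(P(\sigma),\pi)$.* Otherwise $\pi$ is a quotient of $(C\otimes P(\sigma))/(X_1-\lambda,\,X_2-z)$. By [BL], over an algebraic closure of $C$ this representation has length at most two and admissible constituents. Then $\pi$ would be admissible over $C$.

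Choose distinct integers $a_3,\dots,a_n$ with sum $-1$. Let $\eta_i:F^\times\to C^\times$ be unramified with $\eta_i(\varpi)=z^{a_i}$. Put
$$\rho=\pi\boxtimes\eta_3\boxtimes\dots\boxtimes\eta_n,\qquad \Pi=\operatorname{Ind}_{\bar Q}^{\mathrm{GL}_n(F)}\rho,$$
where the tensor products are over $C$ and $\Pi$ is viewed as a representation over $E$.

By (H1), for any weight $\sigma$ of $\mathrm{GL}_n(F)$, the operator $X_1$ acts on $\operatorname{Hom}(P(\sigma),\Pi)$ through the corresponding operator for $\mathrm{GL}_2(F)$. For $i\geq2$, $X_i$ acts by $z^{1+a_3+\dots+a_i}$. So $X_i$ and $\delta_i$ are injective for $2\le i<n$. For $\delta_2$ this uses (ii).

Let $Y\subset\Pi$ be a nonzero subrepresentation, and choose a nonzero map $y:P(\sigma)\to Y$. If $\Delta(\sigma)$ contains some $i\geq2$, then (H2) gives
$$\delta_iX_iP(\sigma)\subset\delta_iP(\sigma')\subset P(\sigma).$$
So $y$ is nonzero on $\delta_iP(\sigma')\cong P(\sigma')$. We may therefore assume $\Delta(\sigma)\subset\{1\}$.

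Choose $w_0$ with $y_M(w_0)\neq0$. By (H3), $(X_2\cdots X_{n-1})^sf_{w_0}$ lies in $P(\sigma)$ for large $s$. Applying $y$ shows that $Y$ contains some $f_w\neq0$. By (2.1), the space $\{w:f_w\in Y\}$ is $R^+$-stable, so it is all of $\rho$ by (i). Hence $Y=\Pi$, and $\Pi$ is irreducible.

The central element $\varpi$ acts on $\Pi$ by $z^{1+\sum a_i}=1$, and the central $\mathcal O^\times$ acts by an $E$-valued character. So $\Pi$ has a central character. The endomorphism $z$ of $\Pi$ is transcendental over $E$. Since $X_2$ acts by $z$ on every $\operatorname{Hom}(P(\sigma),\Pi)$, there is no Hecke eigenvalue. ∎

## References

* [AHHV1] N. Abe, G. Henniart, F. Herzig, M.-F. Vignéras, *A classification of irreducible admissible mod $p$ representations of $p$-adic reductive groups*, J. Amer. Math. Soc. 30 (2017).
* [AHHV2] N. Abe, G. Henniart, F. Herzig, M.-F. Vignéras, *Questions on mod $p$ representations of reductive $p$-adic groups*, preprint (2017).
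* [BL] L. Barthel, R. Livné, *Irreducible modular representations of $\mathrm{GL}_2$ of a local field*, Duke Math. J. 75 (1994).
* [Be] L. Berger, *Central characters for smooth irreducible modular representations of $\mathrm{GL}_2(\mathbb Q_p)$*, Rend. Semin. Mat. Univ. Padova 128 (2012).
* [Br] C. Breuil, *Sur quelques représentations modulaires et $p$-adiques de $\mathrm{GL}_2(\mathbb Q_p)$. I*, Compositio Math. 138 (2003).
* [CL] R. Carter, G. Lusztig, *Modular representations of finite groups of Lie type*, Proc. London Math. Soc. 32 (1976).
* [Em] M. Emerton, *Ordinary parts of admissible representations of $p$-adic reductive groups II*, Astérisque 331 (2010).
* [FLLMR] Z. Feng, H. Lee, R. Li, V. McDonald, N. Reddy, *Non-admissibility of some universal supersingular representations*, arXiv:2605.17836.
* [GK] E. Große-Klönne, *On the universal module of $p$-adic spherical Hecke algebras*, Amer. J. Math. 136 (2014).
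* [GLS] E. Ghate, D. Le, M. Sheth, *Non-admissible irreducible representations of $p$-adic $\mathrm{GL}_n$ in characteristic $p$*, Represent. Theory 27 (2023).
* [GS] E. Ghate, M. Sheth, *On non-admissible irreducible modulo $p$ representations of $\mathrm{GL}_2(\mathbb Q_{p^2})$*, C. R. Math. Acad. Sci. Paris 358 (2020).
* [Ha] J. Hauseux, *Extensions entre séries principales $p$-adiques et modulo $p$ de $G(F)$*, J. Inst. Math. Jussieu 15 (2016).
* [He1] F. Herzig, *A Satake isomorphism in characteristic $p$*, Compos. Math. 147 (2011).
* [He2] F. Herzig, *The classification of irreducible admissible mod $p$ representations of a $p$-adic $\mathrm{GL}_n$*, Invent. Math. 186 (2011).
* [Hey] C. Heyer, *The left adjoint of derived parabolic induction*, arXiv:2204.11581.
* [Hu] D. Huang, *Non-admissible smooth irreducible representations of $\mathrm{GL}_2(F)$ for totally ramified extensions $F/\mathbb Q_p$*, arXiv:2611.06056.
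* [HV] G. Henniart, M.-F. Vignéras, *Comparison of compact induction with parabolic induction*, Pacific J. Math. 260 (2012); arXiv:1111.7276.
* [Ko] K. Kozioł, *Non-equivalence of pro-$p$-Iwahori invariants*, arXiv:2608.19570.
* [Le1] D. Le, *On some nonadmissible smooth irreducible representations for $\mathrm{GL}_2$*, Math. Res. Lett. 26 (2019).
* [Le2] D. Le, *Irreducible smooth representations in defining characteristic without central character*, arXiv preprint (July 2024).
* [LS] D. Le, M. Singh, *On the existence of nonadmissible irreducible smooth representations of $p$-adic $\mathrm{GL}_n$*, arXiv:2611.05552.
* [Mo] S. Morra, *On some representations of the Iwahori subgroup*, J. Number Theory 132 (2012).
* [Se] J.-P. Serre, *Galois Cohomology*, Springer, 1997.
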